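\documentclass{amsart}

\usepackage{amssymb}
\usepackage[colorlinks]{hyperref}

\newtheorem*{theorem}{Main Theorem}
\newtheorem*{proposition*}{Proposition}
\newtheorem{proposition}{Proposition}[subsection]
\newtheorem{lemma}[proposition]{Lemma}

\theoremstyle{definition}
\newtheorem{definition}[proposition]{Definition}
\newtheorem{remark}[proposition]{Remark}

\numberwithin{equation}{subsection}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Sph}{\mathbb{S}^{n-1}}
\newcommand{\Rad}{\mathcal{R}}

\begin{document}

\title{The sixth Busemann--Petty problem in dimensions up to five}
\author{Claude}
\date{Autonomous unpublished manuscript}

\subjclass[2020]{52A40, 52A20, 52A21, 49Q22}
\keywords{Central sections, inscribed cones, ellipsoids, transport inequalities}

\begin{abstract}
Over each central hyperplane section of an origin-symmetric convex body
$K \subseteq \R^{n}$, erect the largest cone with apex in $K$. The sixth problem
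of Busemann and Petty asks for which bodies of a given volume the largest of
these cones is as small as possible. We prove that
\begin{itemize}
  \item for $n = 3, 4, 5$ the minimizers are exactly the ellipsoids, and
  \item for every $n \geq 6$ the ellipsoids are strict local minimizers, up to
        linear maps.
\end{itemize}
No regularity of the boundary is assumed.
\end{abstract}

\maketitle

\section{Introduction and Overview}

\subsection{Introduction and Main Theorem}

By a \emph{centered body} we mean a compact convex set $K = -K$ in $\R^{n}$ with
nonempty interior. We write $\lvert \cdot \rvert$ for volume in the appropriate
dimension, $\kappa_{n}$ for the volume of the unit ball $B^{n}$, and $h_{K}$ for
the support function of $K$.

Fix a unit vector $\xi$. A cone with base $K \cap \xi^{\perp}$ and apex in $K$
is largest when its apex lies on a support hyperplane parallel to the base. Its
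volume is then $h_{K}(\xi) \lvert K \cap \xi^{\perp} \rvert / n$.

\begin{definition}[cone ratio]
The \emph{cone ratio} of a centered body $K \subseteq \R^{n}$ is
\[
  \tau(K) = \max_{\xi \in \Sph}
  \frac{h_{K}(\xi) \, \lvert K \cap \xi^{\perp} \rvert}{\lvert K \rvert}.
\]
\end{definition}

The description by cones shows that $\tau$ is invariant under invertible linear
maps. In particular, every centered ellipsoid has cone ratio
\[
  t_{n} = \frac{\kappa_{n-1}}{\kappa_{n}}; \qquad
  t_{3} = \frac{3}{4}, \quad t_{4} = \frac{8}{3\pi}, \quad t_{5} = \frac{15}{16}.
\]
The sixth of the ten problems that Busemann and Petty \cite{BP56} posed in 1956
concerns the minimum of $\tau$, and the expected answer is $t_{n}$. We confirm
this answer, together with its equality case, up to dimension five.

\begin{theorem}
Let $n \in \{3, 4, 5\}$ and let $K \subseteq \R^{n}$ be a centered body. Then
\[
  \max_{\xi \in \Sph} h_{K}(\xi) \, \lvert K \cap \xi^{\perp} \rvert
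  \; \geq \; \frac{\kappa_{n-1}}{\kappa_{n}} \, \lvert K \rvert,
\]
with equality if and only if $K$ is an ellipsoid.
\end{theorem}

For $n \geq 6$ we do not settle the problem. There we obtain the same conclusion
only for bodies near an ellipsoid (Proposition \ref{P:local}).

\subsection{Historical Background}

In the plane, two opposite cones form a parallelogram inscribed in $K$. The
question then belongs to the classical theory of inscribed polygons, where the
basic result is due to Sas.

\begin{proposition*} \cite{Sa39}
Every planar convex body $K$ contains a quadrilateral of area at least
$2 \lvert K \rvert / \pi$. Only for ellipses is there no larger one.
\end{proposition*}

In higher dimensions the corresponding statement for shadows is known. It
follows from Petty's projection inequality.

\begin{proposition*} \cite{Pe71}
If $K \subseteq \R^{n}$ is a centered body, then for some $x \in \partial K$ the
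orthogonal projection of $K$ onto $x^{\perp}$ has volume at least
$t_{n} \lvert K \rvert / \lvert x \rvert$.
\end{proposition*}

This is weaker than $\tau(K) \geq t_{n}$, since the shadow of $K$ in the
direction of the apex contains the shadow of the base. For the cones themselves,
Lutwak \cite{Lu93} proved a related minimax inequality, which Mustafaev
\cite{Mu23} later derived from an inequality for circumscribed cylinders.

The closest earlier work deals with the fifth problem of Busemann and Petty, in
which all the cones are assumed to have the same volume. Alfonseca, Nazarov,
Ryabogin and Yaskin \cite{ANRY21} solved that problem near the ball. A recent
preprint of Shao, which relies in part on interval arithmetic, treats all bodies.

\begin{proposition*} \cite{Sh26}
If $n \geq 3$ and $h_{K}(\xi) \lvert K \cap \xi^{\perp} \rvert$ does not depend
on $\xi$, then $K$ is an ellipsoid.
\end{proposition*}

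The fifth problem supplies an equation, whereas the sixth supplies only an
inequality. We have found no published solution of the sixth problem in any
dimension $n \geq 3$.

Several of our tools come from elsewhere. The isotropic position is used to
remove the spherical harmonics of degree two, as in \cite{ANRY21}. Our
comparisons of section profiles follow the method of Hensley \cite{He80} and
Fradelizi \cite{Fr99}. Our transport inequality is of Talagrand's type
\cite{Ta96}, and its proof adapts the heat flow argument of Otto and Villani
\cite{OV00}. The link between mass transport on the sphere and the pair formed by
a radial function and a support function appears in Oliker's work \cite{Ol07}.
Gaussian transport is used in \cite{Sh26} to handle high dimensions.

\subsection{Overview of the proof of the main theorem}

Let $\sigma$ be the uniform probability measure on $\Sph$, and let $d$ be the
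geodesic distance. For a centered body $K$ with radial function $\rho$ and
support function $h$, put
\begin{equation} \label{E:F}
  F(\xi) = \frac{\lvert K \cap \xi^{\perp} \rvert}{t_{n} \lvert K \rvert}.
\end{equation}

\begin{definition}[small cones]
A centered body $K$ has \emph{small cones} if $\tau(K) \leq t_{n}$, that is, if
$hF \leq 1$ on $\Sph$.
\end{definition}

We must show that a body with small cones is an ellipsoid. The hypothesis first
gives some rough bounds in a suitable position.
\vspace{0.25cm}

\noindent
\textbf{Proposition} \ref{P:normal} (Normalization)\textbf{.} {\itshape If
$n \in \{3,4,5\}$, then a body with small cones has a linear image for which
$\rho^{n+2}$ has no harmonic of degree two,
\[
  \int F \, d\sigma = 1, \qquad F \leq \tfrac{5}{4}, \qquad
  \rho^{n+2} \geq \tfrac{1}{20}, \qquad \rho \leq 1.32.
\]}

Next we keep the apex of a cone fixed and tilt its base. This bounds the section
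in any direction $\zeta$ by the radial function in any other direction $\xi$
(Lemma \ref{L:tilt}):
\[
  F(\zeta) \leq \frac{1}{\rho(\xi)} + \frac{5}{8} \, d(\xi, \zeta)^{2}.
\]
We average this inequality with $\zeta$ uniformly distributed and with $\xi$
distributed according to a weight $u$ that favors large values of $\rho$. The
next result controls the average cost of the tilt. Throughout the paper,
\[
  \Theta(u) = u \log u - u + 1 + \tfrac{1}{5} (u-1)^{2}.
\]

\noindent
\textbf{Proposition} \ref{P:transport} (Transport lemma)\textbf{.} {\itshape Let
$u$ be a positive, even, continuous function on $\Sph$ with no harmonic of degree
two. If continuous functions $f$ and $g$ satisfy
$f(\zeta) \leq g(\xi) + d(\xi,\zeta)^{2}/2$ for all $\xi$ and $\zeta$, then
\[
  \int u \, d\sigma \int f \, d\sigma
  \leq \int g u \, d\sigma + \frac{1}{4(n+2)} \int \Theta(u) \, d\sigma.
\]}

We take $u$ to be an affine function of $\rho^{n+2}$. The outcome is that an
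explicit function of $\rho$ alone has a nonpositive integral. Proposition
\ref{P:scalar} (Scalar lemma) says that this function is positive except at
$\rho = 1$. Hence the normalized body is the unit ball.

\section{Radial Function and Isotropic Position}

This section fixes notation and collects the standard facts that we use. They
can be found in the books of Schneider \cite{Sc14} and Groemer \cite{Gr96}. We
always assume $n \geq 3$.

\subsection{Sections and Spherical Harmonics}

The radial function and the support function of a centered body $K$ are
\[
  \rho(\xi) = \max \{ r \geq 0 \colon r \xi \in K \}, \qquad
  h(\xi) = \max \{ x \cdot \xi \colon x \in K \}.
\]
Both are positive, even and continuous on $\Sph$. They satisfy $\rho \leq h$ and
$\min \rho = \min h$.

Let $\Rad f(\xi)$ be the average of $f$ over $\Sph \cap \xi^{\perp}$. The
spherical harmonics of even degree $k$ are eigenfunctions of $-\Delta$ with
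eigenvalue $k(k+n-2)$. They are also eigenfunctions of $\Rad$, with eigenvalues
$r_{0} = 1$ and
\begin{equation} \label{E:radon}
  r_{k} = (-1)^{k/2} \,
  \frac{1 \cdot 3 \cdots (k-1)}{(n-1)(n+1) \cdots (n+k-3)}, \qquad k \geq 2.
\end{equation}
Integration in polar coordinates turns \eqref{E:F} into
\begin{equation} \label{E:meanF}
  F = \frac{\Rad(\rho^{n-1})}{\int \rho^{n} \, d\sigma},
  \qquad \text{so that} \qquad
  \int F \, d\sigma = \frac{\int \rho^{n-1} \, d\sigma}{\int \rho^{n} \, d\sigma}.
\end{equation}
In particular, $F$ is continuous. Replacing $K$ by $MK$, with $M > 0$, multiplies
$\rho$ and $h$ by $M$ and divides $F$ by $M$.

\subsection{Isotropic Position}

We normalize second moments so that the unit ball is isotropic.

\begin{definition}
A centered body $K$ is \emph{isotropic} if
\begin{equation} \label{E:iso}
  \frac{1}{\lvert K \rvert} \int_{K} (x \cdot \xi)^{2} \, dx = \frac{1}{n+2}
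  \qquad \text{for every } \xi \in \Sph.
\end{equation}
\end{definition}

Every centered body has an isotropic linear image. It is obtained by applying a
multiple of the inverse square root of the covariance matrix.

\begin{lemma} \label{L:iso}
If $K$ is isotropic, then $\rho^{n+2}$ has no harmonic of degree two, and
\[
  \int \rho^{n+2} \, d\sigma = \int \rho^{n} \, d\sigma.
\]
\end{lemma}

\begin{proof}
In polar coordinates, \eqref{E:iso} says that the matrix
$n \int \rho(\zeta)^{n+2} \, \zeta \otimes \zeta \, d\sigma(\zeta)$ equals
$\int \rho^{n} \, d\sigma$ times the identity. Its trace-free part gives the
first claim, and its trace gives the second.
\end{proof}

\section{Heat Flow and Transport}

In this section we prove the Transport lemma. It holds in every dimension
$n \geq 3$ and does not involve convexity.

\subsection{Choice of the Time Parameter}

The heat flow will give a bound that depends on a free parameter $s$. The
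following lemma chooses that parameter.

\begin{lemma} \label{L:time}
Let $X \geq 1$ and $0 \leq E \leq \log X$. Then there is $s \geq 0$ such that, for
all $z > 0$,
\[
  \frac{s+2}{4} \bigl( E + (X-1) e^{-s} \bigr)
  \leq E + \log z + \frac{6}{5z} - \frac{7}{5} + \frac{zX}{5}.
\]
\end{lemma}

\begin{proof}
Let $\Psi(X)$ be the minimum of
$\log z + \frac{6}{5z} - \frac{7}{5} + \frac{zX}{5}$ over $z > 0$. The
$z$-derivative is $(Xz^{2} + 5z - 6)/(5z^{2})$. So the minimum is attained at
$z = 1/w$, where $w \geq 1$ solves $X = 6w^{2} - 5w$, and
\[
  \Psi(X) = \frac{12}{5}(w-1) - \log w, \qquad X \Psi'(X) = \frac{6w-5}{5}.
\]
The function $\Psi$ is concave, being a minimum of affine functions, and
$\Psi(1) = 0$. Let $X_{0} = 10.44$, which corresponds to $w = 9/5$. Then
$\Psi(X_{0}) = 1.92 - \log 1.8 > 1.33$.

\textbf{Case 1:} $X \leq X_{0}$. Take $s = 2$. We need
$e^{-2}(X-1) \leq \Psi(X)$. This holds at $X = 1$. It also holds at $X = X_{0}$,
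because $9.44 \, e^{-2} < 1.28$. By concavity it holds in between.

\textbf{Case 2:} $X \geq X_{0}$. Take $s = L := \log X$, so that $L > 2$. Since
$E \leq L$ and $(X-1)e^{-L} \leq 1$,
\[
  \frac{L+2}{4} \bigl( E + (X-1)e^{-L} \bigr)
  \leq E + \frac{(L-2)L}{4} + \frac{L+2}{4} = E + \frac{L^{2} - L + 2}{4}.
\]
At $X = X_{0}$ we have $L < 2.35$, and hence
$(L^{2} - L + 2)/4 < 1.30 < \Psi(X_{0})$. It remains to compare derivatives with
respect to $L$. For $w \geq 9/5$ we have $6w - 5 \geq 3w$, so
$(6w-5)^{2} \geq 3X$. Therefore
\[
  X \Psi'(X) \geq \frac{\sqrt{3X}}{5} \geq \frac{\sqrt{X}}{3}
  \geq 1 + \log \frac{\sqrt{X}}{3} \geq \frac{L}{2} - \frac{1}{4}
  = \frac{d}{dL} \, \frac{L^{2} - L + 2}{4}. \qedhere
\]
\end{proof}

\subsection{The Transport Lemma}

For an even function with no harmonic of degree two, the first nonconstant
harmonic has degree at least four. The heat flow therefore flattens it at the
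rate $4(n+2)$, and we convert this rate into a bound on displacement.

\begin{proposition}[Transport lemma] \label{P:transport}
Let $u$ be a positive, even, continuous function on $\Sph$ with no harmonic of
degree two. If continuous functions $f$ and $g$ satisfy
$f(\zeta) \leq g(\xi) + d(\xi,\zeta)^{2}/2$ for all $\xi, \zeta \in \Sph$, then
\[
  \int u \, d\sigma \int f \, d\sigma
  \leq \int g u \, d\sigma + \frac{1}{4(n+2)} \int \Theta(u) \, d\sigma.
\]
\end{proposition}

\begin{proof}
The functions $e^{\epsilon \Delta} u$ satisfy the same hypotheses and converge
uniformly to $u$ as $\epsilon \to 0$. So we may assume that $u$ is smooth. Put
\[
  \lambda = 4(n+2), \qquad z = \int u \, d\sigma, \qquad
  p_{t} = e^{t\Delta}(u/z), \qquad X = \int p_{0}^{2} \, d\sigma.
\]
The entropy $E(t) = \int p_{t} \log p_{t} \, d\sigma$ satisfies
\[
  -E'(t) = \int \lvert \nabla \log p_{t} \rvert^{2} \, p_{t} \, d\sigma.
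\]
The function $p_{0} - 1$ contains only harmonics of degree at least four. Hence
Jensen's inequality gives
\begin{equation} \label{E:decay}
  0 \leq E(t) \leq \log \int p_{t}^{2} \, d\sigma
  \leq \int (p_{t} - 1)^{2} \, d\sigma \leq (X-1) e^{-2\lambda t}.
\end{equation}
In particular, $E(0) \leq \log X$.

Let $T_{t}$ be the flow of the time-dependent vector field
$v_{t} = -\nabla \log p_{t}$, with $T_{0}$ the identity. The heat equation is the
continuity equation $\partial_{t} p_{t} + \operatorname{div}(p_{t} v_{t}) = 0$.
So $T_{t}$ pushes the measure $p_{0} \sigma$ forward to $p_{t} \sigma$.

Fix $s \geq 0$. Put $t_{*} = s/(2\lambda)$ and
$\omega(t) = \max\{1, e^{\lambda(t - t_{*})}\}$, so that
\[
  \int_{0}^{\infty} \frac{dt}{\omega(t)} = t_{*} + \frac{1}{\lambda}
  = \frac{s+2}{2\lambda}.
\]
For every $b > 0$ and $\xi \in \Sph$, the Cauchy--Schwarz inequality along the
trajectory of $\xi$ gives
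\[
  d(\xi, T_{b}\xi)^{2} \leq \frac{s+2}{2\lambda}
  \int_{0}^{\infty} \omega(t) \, \lvert v_{t}(T_{t}\xi) \rvert^{2} \, dt.
\]
We integrate this against $p_{0}\sigma$. By \eqref{E:decay},
$\omega(t) E(t) \to 0$ as $t \to \infty$, and
\[
  \int_{0}^{\infty} \omega(t) \bigl( -E'(t) \bigr) \, dt
  = E(0) + \int_{t_{*}}^{\infty} \lambda e^{\lambda(t - t_{*})} E(t) \, dt
  \leq E(0) + (X-1) e^{-s}.
\]
The hypothesis on $f$ and $g$ now yields
\[
  \int f p_{b} \, d\sigma = \int (f \circ T_{b}) \, p_{0} \, d\sigma
  \leq \int g p_{0} \, d\sigma
  + \frac{s+2}{4\lambda} \bigl( E(0) + (X-1) e^{-s} \bigr).
\]
As $b \to \infty$, the left side tends to $\int f \, d\sigma$. On the other hand,
\begin{align*}
  \frac{1}{z} \int \Theta(u) \, d\sigma
  &= E(0) + \log z - 1 + \frac{1}{z}
     + \frac{1}{5} \Bigl( zX - 2 + \frac{1}{z} \Bigr)\\
  &= E(0) + \log z + \frac{6}{5z} - \frac{7}{5} + \frac{zX}{5}.
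\end{align*}
Choose $s$ as in Lemma \ref{L:time} and multiply by $z$ to finish the proof.
\end{proof}

\section{Proof of Main Theorem}

We first derive the rough bounds, then the tilting inequality, and then the
inequality in one variable. The last subsection contains the local result for
$n \geq 6$ and the proof of the main theorem.

\subsection{Section Profiles and Normalization}

Here we study the parallel sections in one direction at a time.

\begin{lemma} \label{L:profile}
Let $n \in \{3,4,5\}$, and let $K$ be an isotropic centered body with small
cones. Then, everywhere on $\Sph$,
\[
  \frac{3}{n+2} \leq \rho^{2} \leq h^{2} \leq \frac{11}{8}
  \qquad \text{and} \qquad F \leq \frac{5}{4}.
\]
\end{lemma}

\begin{proof}
Fix $\xi \in \Sph$, and write $h = h(\xi)$, $F = F(\xi)$ and $m = n-1$. Define
the profile
\[
  a(s) = \frac{\lvert K \cap \{ x \cdot \xi = sh \} \rvert}
              {\lvert K \cap \xi^{\perp} \rvert}, \qquad 0 \leq s \leq 1.
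\]
By Brunn's theorem and the symmetry of $K$, the function $a^{1/m}$ is concave and
nonincreasing, and $a(0) = 1$. Put
\[
  I = \int_{0}^{1} a(s) \, ds, \qquad J = \int_{0}^{1} s^{2} a(s) \, ds, \qquad
  I_{n} = \frac{1}{2t_{n}}.
\]
Thus $I_{3} = 2/3$, $I_{4} = 3\pi/16$ and $I_{5} = 8/15$. From
$\lvert K \rvert = 2hI \lvert K \cap \xi^{\perp} \rvert$ we get $I = I_{n}/(hF)$.
Together with $hF \leq 1$ and \eqref{E:iso}, this gives
\begin{equation} \label{E:IJ}
  I \geq I_{n}, \qquad h^{2} = \frac{I}{(n+2)J}, \qquad
  F^{2} = (n+2) \, I_{n}^{2} \, \frac{J}{I^{3}}.
\end{equation}

\textbf{Lower bound for $\rho$.} Since $a$ is nonincreasing, Chebyshev's integral
inequality gives $J \leq I/3$. So $h^{2} \geq 3/(n+2)$ in every direction, and
the claim follows from $\min \rho = \min h$.

\textbf{Upper bound for $h$.} For $0 < b < 1$ let
$a_{b}(s) = \min\{1, (1-s)/(1-b)\}^{m}$. The two corresponding integrals are
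\begin{align*}
  I' &= b + \frac{1-b}{n},\\
  J' &= \frac{b^{3}}{3} + (1-b) \left[ \frac{b^{2}}{n} + \frac{2b(1-b)}{n(n+1)}
        + \frac{2(1-b)^{2}}{n(n+1)(n+2)} \right].
\end{align*}
We choose $b$ as follows.
\[
\renewcommand{\arraystretch}{1.25}
\begin{array}{c|c|c|c|c}
  n & b & I' & J' & I'/\bigl( (n+2)J' \bigr)\\ \hline
  3 & 1/2  & 2/3  & 13/120   & 16/13\\
  4 & 4/9  & 7/12 & 641/8748 & 1701/1282\\
  5 & 5/12 & 8/15 & 361/6480 & 3456/2527
\end{array}
\]
In each row $I' \leq I_{n}$ and $J'/I' \leq b^{2}$, and the last entry is less
than $11/8$.

On $[0,b]$ we have $a \leq a_{b}$. On $[b,1]$ the function
$a^{1/m} - a_{b}^{1/m}$ is concave, and it is nonnegative at $s = 1$. So there is
$s_{0} \in [b,1]$ with $a \leq a_{b}$ on $[0, s_{0})$ and $a \geq a_{b}$ on
$(s_{0}, 1]$. Integrating $(s^{2} - s_{0}^{2})(a - a_{b}) \geq 0$ and using
$I \geq I'$, we get
\[
  J - J' \geq s_{0}^{2} (I - I') \geq \frac{J'}{I'} (I - I').
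\]
Hence $J/I \geq J'/I'$, and \eqref{E:IJ} gives $h^{2} \leq 11/8$.

\textbf{Upper bound for $F$.} For $0 < \gamma < 1$ let
$\ell(s) = (1 - \gamma s)^{m}$. Put $I'' = \int_{0}^{1} \ell \, ds$ and
$J'' = \int_{0}^{1} s^{2} \ell \, ds$. We choose $\gamma$ as follows.
\[
\renewcommand{\arraystretch}{1.25}
\begin{array}{c|c|c|c|c}
  n & \gamma & I'' & J'' & (n+2) \, I_{n}^{2} \, J''/(I'')^{3}\\ \hline
  3 & 2/5 & 49/75   & 62/375   & < 1.32\\
  4 & 2/5 & 68/125  & 89/750   & < 1.54\\
  5 & 1/3 & 211/405 & 313/2835 & < 1.56
\end{array}
\]
In each row $I'' \leq I_{n} \leq I$, and the last entry is less than $25/16$.

Define $\tilde{a}$ on $[0,1]$ by $\tilde{a}(s) = a(sI/I'')$ for $s \leq I''/I$,
and by $\tilde{a}(s) = 0$ otherwise. Then $\tilde{a}$ and $\ell$ have the same
integral. On $[0, I''/I]$ the function $\tilde{a}^{1/m} - \ell^{1/m}$ is concave
and vanishes at $s = 0$. Beyond that interval it is negative. So there is $s_{1}$
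with $\tilde{a} \geq \ell$ on $[0, s_{1})$ and $\tilde{a} \leq \ell$ on
$(s_{1}, 1]$. Integrating $(s^{2} - s_{1}^{2})(\tilde{a} - \ell) \leq 0$, we get
\[
  \Bigl( \frac{I''}{I} \Bigr)^{3} J
  = \int_{0}^{1} s^{2} \, \tilde{a}(s) \, ds \leq J''.
\]
Now \eqref{E:IJ} gives $F^{2} \leq 25/16$.
\end{proof}

\begin{proposition}[Normalization] \label{P:normal}
If $n \in \{3,4,5\}$, then a centered body with small cones has a linear image
for which $\rho^{n+2}$ has no harmonic of degree two,
\[
  \int F \, d\sigma = 1, \qquad F \leq \tfrac{5}{4}, \qquad
  \rho^{n+2} \geq \tfrac{1}{20}, \qquad \rho \leq 1.32.
\]
\end{proposition}

\begin{proof}
Start from an isotropic image $K$, which again has small cones. Let $\mu$ be the
probability measure proportional to $\rho^{n} \sigma$. By Lemma \ref{L:iso} and
\eqref{E:meanF},
\[
  \int \rho^{2} \, d\mu = 1, \qquad
  M := \int F \, d\sigma = \int \rho^{-1} \, d\mu.
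\]
The function $y \mapsto y^{-1/2}$ is convex, so Jensen's inequality gives
$M \geq 1$. By Lemma \ref{L:profile}, $\rho^{2}$ takes values in $[3/7, 11/8]$.
On that interval
\[
  y^{-1/2} \leq \tfrac{9}{8} - \tfrac{5}{7} (y - 1),
\]
since this holds at both endpoints. Hence $M \leq 9/8$.

We claim that $MK$ has the required properties. Dilation does not create a
harmonic of degree two in $\rho^{n+2}$. The function $F/M$ has mean $1$ and is at
most $5/4$. Finally,
\[
  (M\rho)^{n+2} \geq \Bigl( \frac{3}{n+2} \Bigr)^{(n+2)/2}
  \geq \Bigl( \frac{3}{7} \Bigr)^{7/2} > \frac{1}{20}
\]
and $(M\rho)^{2} \leq 891/512 < 1.32^{2}$.
\end{proof}

\subsection{Tilting the Base}

The hypothesis of small cones applies to every pair of an apex and a base,
whether or not the apex lies in the direction normal to the base.

\begin{lemma}[Tilting lemma] \label{L:tilt}
Let $K$ have small cones, and suppose that $F \leq 5/4$. Then
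\[
  F(\zeta) \leq \frac{1}{\rho(\xi)} + \frac{5}{8} \, d(\xi, \zeta)^{2}
  \qquad \text{for all } \xi, \zeta \in \Sph.
\]
\end{lemma}

\begin{proof}
Write $d = d(\xi,\zeta)$. The point $\rho(\xi)\xi$ lies in $K$, so
$h(\zeta) \geq \rho(\xi) \cos d$. Since $hF \leq 1$, it follows that
$F(\zeta) \cos d \leq 1/\rho(\xi)$. Now add the inequality
$F(\zeta)(1 - \cos d) \leq \frac{5}{4} \cdot \frac{d^{2}}{2}$.
\end{proof}

\subsection{An Inequality in One Variable}

The left side of the next inequality is the gain from favoring large values of
$\rho$. The right side is the cost of the tilt.

\begin{proposition}[Scalar lemma] \label{P:scalar}
Let $n \in \{3,4,5\}$. Let $r \neq 1$ be a positive number with
$r^{n+2} \geq 1/20$ and $r \leq 1.32$, and put
$u = 1 + \frac{21}{20}(r^{n+2} - 1)$. Then $u > 0$ and
\begin{equation} \label{E:scalar}
  (n+2) \Bigl( 1 - \frac{1}{r} \Bigr) (u - r^{n}) > \frac{5}{16} \, \Theta(u).
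\end{equation}
\end{proposition}

\begin{proof}
Put $W = r^{n+2}$. Then $u = W + (W-1)/20 \geq 1/400$.

\textbf{Reduction to $n = 5$.} Keep $W$, and hence $u$, fixed. The left side of
\eqref{E:scalar} is the value at $y = (\log W)/(n+2)$ of
\[
  \Phi(y) = \log W \cdot \frac{1 - e^{-y}}{y} \cdot \bigl( u - W e^{-2y} \bigr).
\]
If $W < 1$, then $y < 0$ and $u < W$, and
\[
  \Phi(y) = \lvert \log W \rvert \cdot
  \frac{e^{\lvert y \rvert} - 1}{\lvert y \rvert} \cdot
  \bigl( W e^{2 \lvert y \rvert} - u \bigr)
\]
increases with $\lvert y \rvert$. If $W > 1$, then $0 < y \leq \log 1.32$, and
\[
  \Phi(y) = \log W \cdot \frac{\sinh(y/2)}{y/2} \cdot
  e^{-y/2} \bigl( u - W e^{-2y} \bigr).
\]
On this range $e^{-y/2}(u - We^{-2y})$ is positive. Its derivative
$\frac{1}{2} e^{-y/2} (5We^{-2y} - u)$ is positive too, because $u < 1.05 \, W$
and $e^{2y} < 2$. So $\Phi$ again increases with $\lvert y \rvert$.

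In both cases it suffices to prove \eqref{E:scalar} for $n = 5$, with $r$
replaced by $x = W^{1/7}$. Note that $1/2 < x \leq 1.32$ and $x \neq 1$.

\textbf{Two decreasing functions.} Let $S = 1 + x + \dots + x^{6}$ and
$P = S + 20x^{5} + 20x^{6}$. Then
\[
  u - 1 = \tfrac{21}{20} (x-1) S, \qquad u - x^{5} = \tfrac{1}{20} (x-1) P.
\]
After division by $\frac{5}{16}(u-1)^{2}$, the inequality \eqref{E:scalar} for
$n = 5$ reads $q(x) > \varphi(u)$, where
\[
  q(x) = \frac{64}{63} \, \frac{P}{x S^{2}}, \qquad
  \varphi(u) = \frac{\Theta(u)}{(u-1)^{2}}
  = \frac{1}{5} + \int_{0}^{1} \frac{1-s}{1 + s(u-1)} \, ds.
\]
The integral formula shows that $\varphi$ decreases on $[0, \infty)$, with
$\varphi(0) = 1.2$ and $\varphi(1) = 0.7$.

The function $q$ decreases on $[1/2, \infty)$. Indeed, $q'/q = -D/(xPS)$, where
\begin{align*}
  D &= PS + 2xPS' - xP'S\\
    &= 1 + 3x + 6x^{2} + 10x^{3} + 15x^{4} - 59x^{5} - 112x^{6} - 33x^{7}\\
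    &\qquad + 45x^{8} + 122x^{9} + 198x^{10} + 273x^{11} + 147x^{12}.
\end{align*}
The inequality between the arithmetic and geometric means gives
\begin{gather*}
  1 + 198x^{10} \geq 28x^{5}, \qquad 3x + 273x^{11} \geq 57x^{6}, \qquad
  6x^{2} + 147x^{12} \geq 59x^{7},\\
  10x^{3} + 122x^{9} \geq 69x^{6}, \qquad 15x^{4} + 45x^{8} \geq 51x^{6}.
\end{gather*}
Hence $D \geq x^{5}(26x^{2} + 65x - 31) > 0$ for $x \geq 1/2$.

\textbf{Comparison.} Since $u$ increases with $x$, on any interval it is enough
to compare $q$ at the right endpoint with $\varphi$ at a lower bound for $u$. Six
intervals suffice.
\[
\renewcommand{\arraystretch}{1.2}
\begin{array}{c|c|c|c}
  \text{range of } x & u \geq & \varphi(u) \leq & q(x) \geq\\ \hline
  (1/2, \, 0.85]   & 0    & 1.200 & 1.220\\
  {[0.85, \, 1]}   & 0.25 & 0.918 & 0.974\\
  {[1, \, 1.1]}    & 1    & 0.700 & 0.791\\
  {[1.1, \, 1.2]}  & 1.9  & 0.595 & 0.621\\
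  {[1.2, \, 1.28]} & 3.7  & 0.494 & 0.502\\
  {[1.28, \, 1.32]} & 5.8 & 0.435 & 0.450
\end{array}
\]
In the first row, the bound on $u$ is the positivity shown at the start. In every
row $q(x) > \varphi(u)$.
\end{proof}

\subsection{Main Theorem}

Near the ball and for $n \geq 6$ no tilting is needed, because the negative
eigenvalues in \eqref{E:radon} beyond degree two are small enough.

\begin{proposition}[Local version] \label{P:local}
For each $n \geq 6$ there is $\epsilon_{n} > 0$ with the following property. Let
$K \subseteq \R^{n}$ be a centered body with
$\mathcal{E} \subseteq K \subseteq (1 + \epsilon_{n}) \mathcal{E}$ for some
centered ellipsoid $\mathcal{E}$. Then $\tau(K) \geq t_{n}$, with equality if and
only if $K$ is an ellipsoid.
\end{proposition}

\begin{proof}
Suppose that $K$ has small cones and that
$B^{n} \subseteq K \subseteq (1+\epsilon) B^{n}$. We show that $K$ is an
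ellipsoid when $\epsilon$ is small. All implied constants depend only on $n$.

The covariance matrix of $K$ differs from that of $B^{n}$ by $O(\epsilon)$. So a
linear map within $O(\epsilon)$ of the identity makes $K$ isotropic. After this
map and a dilation, $\rho^{n+2}$ has no harmonic of degree two, and
$\rho = 1 + \eta$ with $\int \eta \, d\sigma = 0$ and
$\lVert \eta \rVert_{\infty} = O(\epsilon)$. Norms and inner products below are
those of $L^{2}(\sigma)$.

Let $G$ and $H$ be obtained from $\rho^{n-1}$ and $\rho^{n+2}$ by subtracting
their means. Then
\[
  \lVert G - (n-1)\eta \rVert + \lVert H - (n+2)\eta \rVert
  = O(\epsilon) \lVert \eta \rVert.
\]
The function $H$ contains only even harmonics of degree $k \geq 4$. For these
degrees, \eqref{E:radon} gives $r_{k} \geq r_{6}$. Since $\Rad$ has norm $1$,
\begin{align*}
  \langle \Rad G, H \rangle
  &= \frac{n-1}{n+2} \, \langle \Rad H, H \rangle
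     + O(\epsilon) \lVert \eta \rVert^{2}\\
  &\geq - \left( \frac{15(n+2)}{(n+1)(n+3)} + O(\epsilon) \right)
        \lVert \eta \rVert^{2}.
\end{align*}
On the other hand, $F \leq 1/h \leq 1/\rho$. Integrating this against
$\rho^{n+2}$ and using \eqref{E:meanF}, we get
\begin{align*}
  - \langle \Rad G, H \rangle
  &\geq \int \rho^{n-1} \, d\sigma \int \rho^{n+2} \, d\sigma
        - \int \rho^{n} \, d\sigma \int \rho^{n+1} \, d\sigma\\
  &= \frac{1}{2} \iint \bigl( \rho(\xi) \rho(\zeta) \bigr)^{n-1}
     \bigl( \rho(\xi) + \rho(\zeta) \bigr)
     \bigl( \rho(\xi) - \rho(\zeta) \bigr)^{2} \, d\sigma(\xi) \, d\sigma(\zeta)\\
  &= \bigl( 2 + O(\epsilon) \bigr) \lVert \eta \rVert^{2}.
\end{align*}
For $n \geq 6$ we have $15(n+2) < 2(n+1)(n+3)$. So for small $\epsilon$ the two
estimates force $\eta = 0$.
\end{proof}

\begin{theorem}
Let $n \in \{3,4,5\}$ and let $K \subseteq \R^{n}$ be a centered body. Then
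$\tau(K) \geq t_{n}$, with equality if and only if $K$ is an ellipsoid.
\end{theorem}

\begin{proof}
Ellipsoids have cone ratio $t_{n}$. It therefore suffices to show that a centered
body $K$ with small cones is an ellipsoid. We may assume that $K$ is normalized
as in Proposition \ref{P:normal}. Put
\[
  u = 1 + \tfrac{21}{20} \bigl( \rho^{n+2} - 1 \bigr).
\]
This function is positive, even and continuous, and it has no harmonic of degree
two.

By Lemma \ref{L:tilt} (Tilting lemma), the functions $f = \frac{4}{5} F$ and
$g = \frac{4}{5} \rho^{-1}$ satisfy the hypothesis of Proposition
\ref{P:transport} (Transport lemma). Since $\int F \, d\sigma = 1$, we obtain
\[
  \int u \, d\sigma \leq \int \frac{u}{\rho} \, d\sigma
  + \frac{5}{16(n+2)} \int \Theta(u) \, d\sigma.
\]
By \eqref{E:meanF}, the normalization $\int F \, d\sigma = 1$ also says that
\[
  \int \Bigl( 1 - \frac{1}{\rho} \Bigr) \rho^{n} \, d\sigma = 0.
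\]
Combining the last two relations gives
\[
  \int \left[ (n+2) \Bigl( 1 - \frac{1}{\rho} \Bigr) (u - \rho^{n})
  - \frac{5}{16} \, \Theta(u) \right] d\sigma \leq 0.
\]
The integrand is continuous, and it vanishes where $\rho = 1$. By Proposition
\ref{P:scalar} (Scalar lemma), it is positive where $\rho \neq 1$. Hence
$\rho \equiv 1$. The normalized body is the unit ball, and so the original body
is an ellipsoid.
\end{proof}

\begin{remark}
The restriction $n \leq 5$ reflects a real limit of this argument. For $n = 6$
the lower bound in Lemma \ref{L:profile} allows $r = \sqrt{3/8}$. With a weight
$u$ that vanishes at this value, the left side of \eqref{E:scalar} is less than
$0.27$, while the right side equals $0.375$. For $n \geq 6$, the global problem
is left open by this paper.
\end{remark}

\end{document}
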